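\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ri}{\longrightarrow}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rrk}{\operatorname{\overline{rk}}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}

\begin{document}

\title[The Hanna Neumann inequality for modules]
{The Hanna Neumann inequality for modules and in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
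For a locally indicable group of cohomological dimension $n$ we prove
that the $n$th $L^2$-Betti number is submultiplicative on tensor
products of arbitrary modules. This gives a strengthened Hanna Neumann
inequality in every dimension, a Hanna Neumann inequality for left
ideals in free group algebras over any field, and Mineyev's
submultiplicativity for leafages over these groups without the
deep-fall hypothesis.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The strengthened Hanna Neumann inequality of Friedman \cite{Friedman}
and Mineyev \cite{Mineyev12} says that subgroups $U,V$ of a free group
$F$ satisfy
$$\sum_{UgV\in U\backslash F/V}\rrk(U\cap gVg^{-1})~\leq~
\rrk(U)\,\rrk(V)~,$$
where $\rrk=\max\{\rk-1,0\}$. The reduced rank $\rrk$ is the first
$L^2$-Betti number, and it can be computed by localizing the group ring.

More generally, let $k$ be a field, and let $G$ be a group which is
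either bi-orderable, or else locally indicable with
$\operatorname{char}k=0$. Then $kG$ has a distinguished division ring
of fractions $D$, recalled in \S\ref{S1}. For free $G$ it is Cohn's
universal localization of $kG$ at the full matrices \cite{Lewin}. The
\emph{Betti numbers} of a left $kG$-module $M$ are
$$\beta_n(M)~=~\dim_D H_n(G;M\otimes D)~\in~\{0,1,2,\dots,\infty\}~.$$
Here and below $\otimes$ is over $k$, the action of $G$ is diagonal,
and $0\cdot\infty=0$. For $k=\bC$ the number $\beta_n(k[G/U])$ is the
$L^2$-Betti number $b^{(2)}_n(U)$. The inequality above thus says that
$\beta_1$ is submultiplicative on the permutation modules of a free
group.
\medskip

The \emph{submultiplicativity problem} asks how far this extends: from
permutation modules to all modules, and from graphs to complexes of
higher dimension. The second question was raised by Mineyev
\cite{Mineyev11}, \cite{Mineyev12}, in terms of the $\ell^2$-cycles of
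certain complexes which he called leafages. He proved the inequality for
left-orderable groups under an analytic assumption, the deep-fall
property, which he established for graphs.
\medskip

We answer both questions for the groups above. The result for modules
is proved in \S\ref{S2} (Theorem \ref{top}).

\begin{theorem}\label{A}
If $\cd_kG\leq n$, then all left $kG$-modules $M,N$ satisfy
$$\beta_n(M\otimes N)~\leq~\beta_n(M)\,\beta_n(N)~.$$
In particular, this holds with $n=1$ for free groups over every field.
\hfill$\Box$
\end{theorem}

The applications are in \S\ref{S3} (Theorems \ref{subgroups},
\ref{ideals}, \ref{leafages}).

\begin{theorem}\label{B}
{\rm (i)} Let $G$ be locally indicable with $\cd_\bC G\leq n$. Any
subgroups $U,V$ of $G$ satisfy
$$\sum_{UgV\in U\backslash G/V}b_n^{(2)}(U\cap gVg^{-1})~\leq~
b_n^{(2)}(U)\,b_n^{(2)}(V)~.$$
{\rm (ii)} Let $I,J$ be left ideals in the group algebra $kF$ of a free
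group over any field, and let $I\wedge J$ be the annihilator of
$1\otimes 1$ in $kF/I\otimes kF/J$. Then
$$\rrk(I\wedge J)~\leq~\rrk(I)\,\rrk(J)~.$$
{\rm (iii)} Let a locally indicable group act freely on a complex $X$ of
any dimension, and let $Y,Y'$ be cocompact leafages over $X$. For every
$i$ the von Neumann dimensions $a_i^{(2)}$ of the spaces of
$\ell^2$-cycles in degree $i$ satisfy
$$a_i^{(2)}(Y\times_XY')~\leq~a_i^{(2)}(Y)\,a_i^{(2)}(Y')~.$$
\hfill$\Box$
\end{theorem}

The case $n=1$ of \ref{B} (i) is the theorem of Friedman and Mineyev.
The formulation in terms of modules is due to Jaikin-Zapirain
\cite{Jaikin}, who proved the pro-$p$ analogue and gave a new proof for
abstract free groups. His argument for abstract groups uses the special
form of a permutation module for one of the two factors. Related
conjectures over fields, pairing one subgroup with one module, are in
Shomrat \cite{Shomrat}. As far as we know, Theorem \ref{A} for two
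arbitrary modules is new even for free groups, and \ref{B} (i) is new
for $n\geq2$. The theorems of Antol\'{\i}n and Jaikin-Zapirain
\cite{AJ} and of Fisher and Morales \cite{FM} concern degree $1$ in
certain groups of dimension $2$, and do not follow from ours.
\medskip

The proof computes a dimension over $D$ by counting leading terms of
formal series. These leading terms are a linear version of Mineyev's
order-essential edges; see also Dicks \cite{Dicks}. We then remove one
tensor factor by untwisting its action, a device familiar from work on
twisted $L^2$-Betti numbers such as \cite{KS}. For bi-orderable groups
Theorem \ref{A} needs only the Malcev--Neumann construction. For locally
indicable groups we also use theorems of Gr\"ater \cite{Grater} and of
Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL}.
\medskip

We do not settle Mineyev's question for all torsion-free groups. A
positive answer in that generality would include a part of the Atiyah
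problem (Remark \ref{limits}). The constant $1$ in \ref{B} (i) is sharp
for every $n$, and the inequality can fail below the top degree
(Examples \ref{sharp}, \ref{below}).

\section{Leading terms}\label{S1}

A group is \emph{locally indicable} if each of its nontrivial finitely
generated subgroups maps onto $\bZ$. A \emph{division ring of fractions}
of $kG$ is a division ring $D$ which contains $kG$ and is generated by
it. It is \emph{Hughes-free} if the following holds whenever $H\leq G$
is finitely generated and $H/K=\langle tK\rangle$ is an infinite cyclic
quotient: the powers $t^j$ $(j\in\bZ)$ are linearly independent over the
division subring generated by $kK$. For locally indicable $G$ there is
at most one such $D$, up to isomorphism over $kG$ \cite{Hughes}.

\begin{hypothesis}\label{hyp}
Unless otherwise stated, $k$ is a field, $G$ is a locally indicable
group, and $D$ is a Hughes-free division ring of fractions of $kG$.
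\hfill$\Box$
\end{hypothesis}

Give $G$ a left-invariant total order. Let
$$\bS~=~k((G))$$
be the vector space of functions $\xi:G\to k$ with well-ordered support,
written as series $\sum\xi(g)g$. It is a left $kG$-module, with
$(h\xi)(g)=\xi(h^{-1}g)$. Write $v(\xi)$ for the least element of the
support, with $v(0)=\infty$.

\begin{example}\label{bi}
If the order is bi-invariant then $\bS$ is a division ring, by the
theorem of Malcev and Neumann \cite{Malcev}, \cite{Neumann}, and
$v(\xi\eta)=v(\xi)v(\eta)$. The division subring $D$ generated by $kG$
is Hughes-free, since the subring generated by $kK$ consists of series
supported in $K$. So Hypothesis \ref{hyp} holds over every field for
bi-orderable groups. These include free groups and right-angled Artin
groups.
\end{example}

\begin{example}\label{zero}
By \cite{JL}, Hypothesis \ref{hyp} holds for every locally indicable
group if $\operatorname{char}k=0$. For $k=\bC$ the ring $D$ is the
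division closure of $\bC G$ in the algebra $\cU(G)$ of operators
affiliated to the group von Neumann algebra. In particular, the rank
over $D$ of a matrix over $\bC G$ is its von Neumann rank.
\end{example}

A left-invariant order is \emph{Conradian} if for all $g,h>1$ there is
an $m\geq1$ with $gh^m>h$. Bi-invariant orders are Conradian, and every
locally indicable group has a Conradian order \cite{Brodskii}. Fix one.
We use the following theorem, which builds on work of Dubrovin
\cite{Dubrovin}.

\begin{theorem}[Gr\"ater {\cite[\S\S7--8]{Grater}}]\label{action}
The action of $kG$ on $\bS$ extends to an action of $D$ by $k$-linear
maps, such that every nonzero $d\in D$ satisfies
\begin{equation}\label{mono}
v(\xi)\leq v(\eta)\quad\Longleftrightarrow\quad v(d\xi)\leq v(d\eta)
\qquad(\xi,\eta\in\bS)~.
\end{equation}
\end{theorem}

In the situation of Example \ref{bi} this is immediate: $D$ acts by left
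multiplication, and \eqref{mono} follows from $v(d\xi)=v(d)v(\xi)$.
\medskip

Let $\bS_+\subset\bS$ be the subspace of series supported in
$\{g\geq1\}$. Write $\delta\in\bS_+$ for the series with the single term
$1\in G$. Define the subring
$$\cO~=~\{d\in D\mid d\,\bS_+\subset\bS_+\}~,$$
and put $\overline d=(d\delta)(1)\in k$ for $d\in\cO$.

\begin{lemma}\label{valuation}
{\rm (i)} If $d\in D$ is nonzero then $d\in\cO$ or $d^{-1}\in\cO$.\\
{\rm (ii)} If $d\in\cO$ and $\xi\in\bS_+$ then
$(d\xi)(1)=\overline d\,\xi(1)$.
\end{lemma}

\begin{proof}
(i) By \eqref{mono}, $d\in\cO$ as soon as $v(d\delta)\geq1$. Otherwise
$v(d\delta)<v(\delta)$. Applying \eqref{mono} to $d^{-1}$ then gives
$v(\delta)<v(d^{-1}\delta)$, so that $d^{-1}\in\cO$.\\
(ii) We may assume $d\neq0$. The series $\eta=\xi-\xi(1)\delta$ has
$v(\eta)>v(\delta)$. Hence $v(d\eta)>v(d\delta)\geq1$, and
$(d\eta)(1)=0$.
\end{proof}

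\begin{lemma}\label{echelon}
Let $Z\subset D^m$ be a right $D$-subspace of dimension $r$. There are
distinct indices $i_1,\dots,i_r$ and a basis $z_1,\dots,z_r$ of $Z$ such
that all the coordinates of the $z_j$ lie in $\cO$, and the $i_l$th
coordinate of $z_j$ is $1$ for $l=j$ and $0$ for $l\neq j$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being empty. The relation
$d'd^{-1}\in\cO$ between nonzero elements $d,d'$ is transitive because
$\cO$ is a ring, and it is total by Lemma \ref{valuation} (i). So a
nonzero vector $(d_1,\dots,d_m)\in Z$ has a nonzero coordinate $d_{i_1}$
with $d_id_{i_1}^{-1}\in\cO$ for all $i$. Multiplying on the right by
$d_{i_1}^{-1}$ gives a vector $z\in Z\cap\cO^m$ with $i_1$th
coordinate~$1$.

The vectors of $Z$ with $i_1$th coordinate $0$ form a subspace of
dimension $r-1$. Choose $i_2,\dots,i_r$ and $z_2,\dots,z_r$ for this
subspace. Let $c_j\in\cO$ be the $i_j$th coordinate of $z$, and put
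$z_1=z-\sum_{j\geq2}z_jc_j$.
\end{proof}

For a $k$-vector space $W$ we identify $W\otimes\bS$ with the space of
functions $G\to W$ which have well-ordered support and take their values
in a finite-dimensional subspace. Since $D$ is a division ring, a right
$D$-subspace $Z\subset W\otimes D$ gives a subspace
$$\widehat Z~=~Z\otimes_D\bS~\subset~(W\otimes D)\otimes_D\bS~=~
W\otimes\bS~.$$

\begin{defin}
The \emph{leading space} of $Z$ is the $k$-subspace
$$L(Z)~=~\{\xi(1)\mid\xi\in\widehat Z\cap(W\otimes\bS_+)\}~\subset~W~.$$
\end{defin}

\begin{prop}\label{count}
$\dim_kL(Z)=\dim_DZ$.
\end{prop}

\begin{proof}
The space $L(Z)$ is the directed union of the leading spaces of the
finite-dimensional subspaces of $Z$. We may therefore assume that
$\dim_DZ=r$ is finite, and then that $W=k^m$. Choose $i_j$ and $z_j$ as
in Lemma \ref{echelon}. The elements of $\widehat Z$ are the sums
$$\xi~=~\sum_jz_j\xi_j\qquad(\xi_j\in\bS)~,$$
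and the $i_j$th coordinate of $\xi$ is $\xi_j$. As $z_j\in\cO^m$, it
follows that $\xi\in(\bS_+)^m$ if and only if every $\xi_j$ lies in
$\bS_+$. In that case Lemma \ref{valuation} (ii) gives
$$\xi(1)~=~\sum_j\overline z_j\,\xi_j(1)~,$$
with the bar applied to each coordinate. The scalars $\xi_j(1)$ are
arbitrary. The vectors $\overline z_1,\dots,\overline z_r\in k^m$ are
linearly independent, as their coordinates $i_1,\dots,i_r$ form an
identity matrix. So they are a basis of $L(Z)$.
\end{proof}

\section{Tensor products}\label{S2}

Fix a homomorphism of right $kG$-modules
$$\partial~:~C\ri C'~,$$
with $C$ free on a basis $E$, not necessarily finite. For each left
$kG$-module $P$ it induces a map
$$\partial_P~:~\bigoplus_{e\in E}P~=~C\otimes_{kG}P\ri
C'\otimes_{kG}P~,$$
which is natural in $P$.

\begin{defin}
A \emph{coefficient system} is a left $kG$-module $M$ together with
$k$-subspaces $M_e\subset M$ $(e\in E)$. It is \emph{full} if $M_e=M$
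for all $e$. The tensor product of two systems is the module $M\otimes N$
with the subspaces $M_e\otimes N_e$. The \emph{cycle space} of $M$ is
the right $D$-vector space
$$Z(M)~=~\ker(\partial_{M\otimes D})\cap
\Big(\bigoplus_{e\in E}M_e\Big)\otimes D~,$$
and its dimension is denoted by $a(M)$.
\end{defin}

The identification $(M\otimes D)\otimes_D\bS=M\otimes\bS$ respects the
diagonal actions of $G$, and the functor $-\otimes_D\bS$ is exact.
Therefore
\begin{equation}\label{cycles}
\widehat{Z(M)}~=~\ker(\partial_{M\otimes\bS})\cap
\Big(\bigoplus_{e\in E}M_e\Big)\otimes\bS~.
\end{equation}
We write $L(M)\subset\bigoplus_eM_e$ for the leading space of $Z(M)$.

Choose a well-ordering of $E$. Let $L_e(M)\subset M_e$ consist of the
$e$-components of those elements of $L(M)$ whose components vanish at
all $e'>e$.

\begin{lemma}\label{graded}
$a(M)=\sum_{e\in E}\dim_kL_e(M)$.
\end{lemma}

\begin{proof}
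For each $e$, lift a basis of $L_e(M)$ to elements of $L(M)$ vanishing
at all $e'>e$. Taken together, these lifts are linearly independent, as
one sees at the largest index occurring in a relation. They span $L(M)$,
by induction on the largest index at which an element is nonzero. Now
apply Proposition \ref{count}.
\end{proof}

The reason for passing from $D$ to $\bS$ is that a series can be
multiplied term by term by an arbitrary function on $G$. This allows a
tensor factor to be removed, using any linear functional on it.

\begin{lemma}\label{contract}
Let $M,N$ be left $kG$-modules, and let $\lambda:N\to k$ be $k$-linear.
The formula
$$(T_\lambda\xi)(g)~=~\big(1\otimes(\lambda\circ g^{-1})\big)\,\xi(g)$$
defines a $kG$-module morphism
$$T_\lambda~:~M\otimes N\otimes\bS\ri M\otimes\bS~.$$
It does not enlarge supports, and
$(T_\lambda\xi)(1)=(1\otimes\lambda)\,\xi(1)$. For any subspace
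$M_0\subset M$ it sends $M_0\otimes N\otimes\bS$ into $M_0\otimes\bS$.
\end{lemma}

\begin{proof}
If $\xi$ takes values in $M_0\otimes N$ then $T_\lambda\xi$ takes values
in $M_0$, and it vanishes wherever $\xi$ does. For a given $\xi$ we can
take $M_0$ finite-dimensional, so $T_\lambda\xi\in M\otimes\bS$. It
remains to check equivariance. The diagonal action is
$(h\xi)(g)=(h\otimes h)\,\xi(h^{-1}g)$, so that
\begin{align*}
(T_\lambda(h\xi))(g)~
&=~\big(h\otimes(\lambda\circ g^{-1}h)\big)\,\xi(h^{-1}g)\\
&=~h\,(T_\lambda\xi)(h^{-1}g)~=~(h\,T_\lambda\xi)(g)~.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{inclusion}
For all coefficient systems $M,N$ and all $e\in E$,
$$L_e(M\otimes N)~\subset~L_e(M)\otimes L_e(N)~.$$
\end{prop}

\begin{proof}
Let $w\in L_e(M\otimes N)$. By \eqref{cycles} there is an element
$$\xi~=~(\xi_f)_{f\in E}~\in~\bigoplus_{f\in E}
M_f\otimes N_f\otimes\bS_+$$
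in the kernel of $\partial_{M\otimes N\otimes\bS}$, with $\xi_e(1)=w$
and $\xi_f(1)=0$ for $f>e$.

Let $\lambda:N\to k$ be $k$-linear. By Lemma \ref{contract} and the
naturality of $\partial_P$, the element $(T_\lambda\xi_f)_{f\in E}$ lies
in $\bigoplus_fM_f\otimes\bS_+$ and in the kernel of
$\partial_{M\otimes\bS}$. Its value at $1$ has $e$-component
$(1\otimes\lambda)w$, and vanishes at all $f>e$. Hence
$$(1\otimes\lambda)w~\in~L_e(M)~.$$
By symmetry, $(\mu\otimes1)w\in L_e(N)$ for every $k$-linear
$\mu:M\to k$.

Write $w=\sum m_j\otimes n_j$ with the $m_j$ linearly independent and
the $n_j$ linearly independent. Choosing $\lambda$ dual to the $n_j$ and
$\mu$ dual to the $m_j$ shows that $m_j\in L_e(M)$ and $n_j\in L_e(N)$
for all $j$.
\end{proof}

\begin{theorem}\label{main}
All coefficient systems $M,N$ satisfy
$$a(M\otimes N)~\leq~\sum_{e\in E}\dim_kL_e(M)\,\dim_kL_e(N)~\leq~
a(M)\,a(N)~.$$
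\end{theorem}

\begin{proof}
Combine Lemma \ref{graded} and Proposition \ref{inclusion}.
\end{proof}

\begin{theorem}\label{top}
If $\cd_kG\leq n$, then
$\beta_n(M\otimes N)\leq\beta_n(M)\,\beta_n(N)$ for all left
$kG$-modules $M,N$.
\end{theorem}

\begin{proof}
Choose a resolution
$$0\ri P_n\xrightarrow{~d~}P_{n-1}\ri\dots\ri P_0\ri k\ri0$$
by projective right $kG$-modules, with $P_{-1}=0$ if $n=0$. Choose $Q$
with $P_n\oplus Q$ free, and take
\begin{equation}\label{topmap}
\partial~=~d\oplus1~:~C=P_n\oplus Q\ri C'=P_{n-1}\oplus Q~.
\end{equation}
Then $\ker\partial_P=H_n(G;P)$ for every $P$. So the full system on a
module $M$ has $a(M)=\beta_n(M)$, and Theorem \ref{main} applies.
\end{proof}

\section{Subgroups, ideals and leafages}\label{S3}

For a subgroup $U\leq G$ define
$$b_n(U)~=~\dim_DH_n(U;D)~.$$
The map $gU\otimes d\mapsto g\otimes g^{-1}d$ is an isomorphism
$k[G/U]\otimes D\cong kG\otimes_{kU}D$. So Shapiro's lemma gives
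$b_n(U)=\beta_n(k[G/U])$. For $k=\bC$ we have
$$H_n(U;D)\otimes_D\cU(G)~=~H_n(U;\cU(G))$$
by Example \ref{zero}. The right-hand side has dimension $b_n^{(2)}(U)$
over $\cU(G)$ \cite[Chapters 6 and 8]{Luck}, and therefore
$b_n(U)=b_n^{(2)}(U)$.

For a $G$-set $\Omega$ it follows that $\beta_n(k[\Omega])$ is the sum
of the numbers $b_n(G_\omega)$, with $G_\omega$ the stabilizer of
$\omega$ and one $\omega$ taken from each orbit.

\begin{theorem}\label{subgroups}
Suppose that $\cd_kG\leq n$, and let $U,V$ be subgroups of $G$.\\
{\rm (i)} We have
$$\sum_{UgV\in U\backslash G/V}b_n(U\cap gVg^{-1})~\leq~
b_n(U)\,b_n(V)~.$$
{\rm (ii)} Suppose that $b=b_n(U)$ is finite, and let $r\geq1$. Summing
over the $G$-orbits of $r$-tuples of distinct cosets
$(g_1U,\dots,g_rU)$, we have
$$\sum b_n(g_1Ug_1^{-1}\cap\dots\cap g_rUg_r^{-1})~\leq~
b(b-1)\cdots(b-r+1)~.$$
In particular, all these Betti numbers vanish when $r>b$.
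\end{theorem}

\begin{proof}
(i) The orbits of $G/U\times G/V$ correspond to the double cosets $UgV$,
with stabilizers $U\cap gVg^{-1}$. Apply Theorem \ref{top} to $k[G/U]$
and $k[G/V]$.\\
(ii) We use the map \eqref{topmap} and full coefficient systems. A
$kG$-module morphism $P\to P'$ sends $L_e(P)$ into $L_e(P')$, by
\eqref{cycles}.

Put $\Omega=G/U$ and $M=k[\Omega]$. The diagonal map
$M\to M\otimes M$, $\omega\mapsto\omega\otimes\omega$, sends $L_e(M)$
into $L_e(M)\otimes L_e(M)$, by Proposition \ref{inclusion}. Applying
the coordinate functionals to the second factor shows that if
$\sum c_\omega\omega\in L_e(M)$, then each $c_\omega\omega\in L_e(M)$.
So $L_e(M)=k[\Omega_e]$ for a subset $\Omega_e\subset\Omega$, and
$\sum_e|\Omega_e|=b$ by Lemma \ref{graded}.

Write $\Omega^{(r)}$ for the set of $r$-tuples of distinct elements of
$\Omega$, so that $k[\Omega^{(r)}]$ is a submodule of $M^{\otimes r}$.
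Proposition \ref{inclusion}, applied $r-1$ times, gives
$$L_e(k[\Omega^{(r)}])~\subset~k[\Omega^{(r)}]\cap
k[\Omega_e]^{\otimes r}~=~k[\Omega_e^{(r)}]~.$$
Hence $\beta_n(k[\Omega^{(r)}])\leq\sum_e|\Omega_e^{(r)}|$. This is at
most the number of $r$-tuples of distinct elements in the disjoint union
of the $\Omega_e$, which is $b(b-1)\cdots(b-r+1)$.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a group with a locally indicable subgroup $G$ of finite
index $m$, such that $\cd_\bC G\leq n$. Any subgroups $U,V$ of $\Gamma$
satisfy
$$\sum_{UgV\in U\backslash\Gamma/V}b_n^{(2)}(U\cap gVg^{-1})~\leq~
m\,b_n^{(2)}(U)\,b_n^{(2)}(V)~.$$
\end{corollary}

\begin{proof}
For a $\Gamma$-set $\Omega$ let $b(\Omega)$ be the sum over the orbits
of the $n$th $L^2$-Betti numbers of the stabilizers. The $G$-orbits in
$\Gamma/U$ have stabilizers conjugate to finite index subgroups of $U$,
and the indices add up to $m$. Since $L^2$-Betti numbers are multiplied
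by the index, the $G$-module $\bC[\Omega]$ has
$\beta_n(\bC[\Omega])=m\,b(\Omega)$. Theorem \ref{top} now gives
$$m\,b(\Gamma/U\times\Gamma/V)~\leq~m^2\,b(\Gamma/U)\,b(\Gamma/V)~.
\qedhere$$
\end{proof}

The next consequence does not mention Betti numbers. Write $F_2$ for the
free group of rank $2$.

\begin{corollary}
Let $G$ be locally indicable with $\cd_\bC G\leq n$. Let $U,V\leq G$
have classifying spaces with $r$ and $s$ cells of dimension $n$
respectively. There are at most $rs$ double cosets $UgV$ for which
$U\cap gVg^{-1}$ contains a copy of the direct product $(F_2)^n$.
\end{corollary}

\begin{proof}
Take $k=\bC$. We have $b_n(U)\leq r$ and $b_n(V)\leq s$. A subgroup
$K\cong(F_2)^n$ has $b_n(K)=1$, by the K\"unneth formula. If
$K\leq H\leq G$, then Theorem \ref{subgroups} (i) for the pair $H,K$
gives
$$1~=~b_n(H\cap K)~\leq~b_n(H)\,b_n(K)~=~b_n(H)~.$$
So each of the double cosets in question contributes at least $1$ to the
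sum in Theorem \ref{subgroups} (i) for the pair $U,V$.
\end{proof}

Now let $F$ be a free group, with $k$ any field. Every left ideal $I$ of
$kF$ is a free module of well-defined rank \cite{Cohn}, and we put
$\rrk(I)=\max\{\rk(I)-1,0\}$. For left ideals $I,J$ define the left
ideal
$$I\wedge J~=~\Big\{\sum c_gg\in kF~\Big|~
\sum c_g\,g\otimes g\in I\otimes kF+kF\otimes J\Big\}~.$$
This is the annihilator of $1\otimes1\in kF/I\otimes kF/J$.

\begin{example}
For $U\leq F$ let $I_U$ be the left ideal generated by the elements
$u-1$ $(u\in U)$. Then $kF/I_U=k[F/U]$ and $\rk(I_U)=\rk(U)$, and
$$I_U\wedge I_V~=~I_{U\cap V}~.$$
So the operation $\wedge$ extends the intersection of subgroups to all
left ideals.
\end{example}

\begin{theorem}\label{ideals}
All left ideals $I,J$ of $kF$ satisfy
$$\rrk(I\wedge J)~\leq~\rrk(I)\,\rrk(J)~.$$
In particular, if $I$ and $J$ are finitely generated then so is
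$I\wedge J$.
\end{theorem}

\begin{proof}
Hypothesis \ref{hyp} holds for $F$ by Example \ref{bi}. The module
$kF\otimes D$ is induced from the trivial subgroup. So it has no higher
homology, and $g\otimes d\mapsto g^{-1}d$ identifies
$H_0(F;kF\otimes D)$ with $D$. If $B$ is a basis of $I$, we obtain an
exact sequence
$$0\ri H_1(F;kF/I\otimes D)\ri\bigoplus_BD\ri D~.$$
On the summand of $\sum c_gg\in B$ the last map is left multiplication
by $\sum c_gg^{-1}\neq0$. It is therefore onto unless $I=0$, and in all
cases
$$\beta_1(kF/I)~=~\rrk(I)~.$$
Since $H_2(F;-)=0$, a submodule has $\beta_1$ no larger than that of the
ambient module. Now $kF/(I\wedge J)$ is a submodule of
$kF/I\otimes kF/J$, and Theorem \ref{top} applies with $n=1$.
\end{proof}

We turn to Mineyev's question. Let $X$ be a CW complex on which $G$ acts
cellularly, and freely on the set of cells. A \emph{leafage} over $X$ is
a $G$-CW complex $Y$ with a $G$-map $Y\to X$ which takes each component
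isomorphically onto a subcomplex. The fibre product $Y\times_XY'$ of two
leafages is the disjoint union, over all pairs of components, of the
intersections of these subcomplexes.

Regard cellular chain complexes over $k$ as right $kG$-modules, by
$xg=g^{-1}x$, and define
$$a_i(Y)~=~\dim_D\ker\big(C_i(Y)\otimes_{kG}D\ri
C_{i-1}(Y)\otimes_{kG}D\big)~.$$
Suppose that $k=\bC$ and that $Y$ is cocompact. Then $a_i(Y)$ is the von
Neumann dimension $a_i^{(2)}(Y)$ of the kernel of the $\ell^2$-boundary
operator. Indeed, by Example \ref{zero} both numbers are obtained by
subtracting the rank of the boundary matrix from the number of orbits of
$i$-cells. The fibre product of cocompact leafages is again cocompact,
since each has only finitely many cells over a given cell of $X$.

\begin{theorem}\label{leafages}
For all leafages $Y,Y'$ over $X$ and all $i\geq0$,
$$a_i(Y\times_XY')~\leq~a_i(Y)\,a_i(Y')~.$$
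\end{theorem}

\begin{proof}
Orient the cells of $X$ invariantly. Take $\partial$ to be the boundary
map $C_i(X)\to C_{i-1}(X)$, and $E$ to be a set of representatives for
the orbits of $i$-cells.

Let $\Omega$ be a $G$-set, and let $Y_\omega\subset X$
$(\omega\in\Omega)$ be subcomplexes with $gY_\omega=Y_{g\omega}$. Put
$Y=\coprod_\omega Y_\omega$ and $M=k[\Omega]$. Then $C_*(Y)$ is the
subcomplex of $C_*(X)\otimes M$ spanned by the elements
$x\otimes\omega$, with $x$ a cell of $Y_\omega$. In each degree it is a
direct summand as a $kG$-module, so it remains a subcomplex after
applying $-\otimes_{kG}D$. There is an isomorphism of complexes
$$(C_*(X)\otimes M)\otimes_{kG}D~\cong~
C_*(X)\otimes_{kG}(M\otimes D)~;~
(x\otimes m)\otimes d\mapsto x\otimes(m\otimes d)~.$$
It takes $C_i(Y)\otimes_{kG}D$ onto $\bigoplus_eM_e\otimes D$, where
$M_e$ is spanned by the $\omega$ for which $e$ is a cell of $Y_\omega$.
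For this coefficient system we thus have $a(M)=a_i(Y)$.

A leafage is of this form, with $\Omega$ its set of components. The
fibre product $Y\times_XY'$ is of this form as well, for the family
$Y_\omega\cap Y'_{\omega'}$ indexed by $\Omega\times\Omega'$. Its
coefficient system is the tensor product of the systems of $Y$ and $Y'$.
So the result follows from Theorem \ref{main}.
\end{proof}

\begin{example}\label{sharp}
The group $G=(F_2)^n$ is bi-orderable, with $\cd G=n$ and
$b_n^{(2)}(G)=1$. A subgroup $U$ of finite index has
$b_n^{(2)}(U)=[G:U]$. If $U$ and $V$ both have finite index, then both
sides of the inequality in Theorem \ref{B} (i) are equal to the number
of elements of $G/U\times G/V$.
\end{example}

\begin{example}\label{below}
The assumption $\cd_kG\leq n$ cannot be dropped. Consider the standard
example of the failure of Howson's property: in the bi-orderable group
$$G~=~\langle x,y\rangle\times\langle t\rangle~=~F_2\times\bZ$$
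take $U=\langle x,y\rangle$ and $V=\langle xt,y\rangle$. Both are free
of rank $2$, so $b_1^{(2)}(U)=b_1^{(2)}(V)=1$. Their intersection is the
normal closure of $y$ in $U$, which is free of infinite rank. So
$b_1^{(2)}(U\cap V)=\infty$.
\end{example}

\begin{remark}\label{limits}
Some condition on the group is needed in Theorem \ref{B} (iii). Taking
$Y=Y'=X$ gives $a_i^{(2)}(X)\leq a_i^{(2)}(X)^2$, so that
$a_i^{(2)}(X)$ cannot lie strictly between $0$ and $1$. This fails for
the free action of $\bZ/2$ on a circle, which has $a_1^{(2)}=1/2$. For a
torsion-free group the absence of such values is a special case of the
integrality asked for in the Atiyah problem. In Theorems \ref{main} and
\ref{top} local indicability enters only through Theorem \ref{action}.
They hold for any left-ordered group and any division ring containing
$kG$ which acts on $k((G))$ in the way described there.
\end{remark}

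\end{document}
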